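# The θ = 1 conjecture and Kloosterman fractions over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We evaluate the mean square of an $L$-function times a Dirichlet polynomial with arbitrary coefficients, in the function field analogue of the $t$-aspect. The length of the polynomial may be any power $\theta<1$ of the conductor, provided that the constant field, which stays fixed, is large in terms of $\theta$. This is the function field form of a conjecture of Balasubramanian, Conrey and Heath-Brown. In the same regime we obtain the square-root bound for the bilinear forms with Kloosterman fractions of Duke, Friedlander and Iwaniec.

## 1. Introduction

### 1.1. Summary of results

**1.1.1.** Fix a prime power $q$, and put $|m|=q^{\deg m}$ for $m\in\mathbf F_q[t]$. The counterparts of the characters $n\mapsto n^{i\tau}$ are the unitary characters of $\mathbf F_q((1/t))^\times/\mathbf F_q^\times$. For $T\ge3$, let $\mathcal F_T$ consist of those which are trivial on $1+t^{-T}\mathbf F_q[[1/t]]$ but not on $1+t^{1-T}\mathbf F_q[[1/t]]$. This is a finite union of circles, and we give it the uniform probability measure. Put $L(s,\chi)=\sum_{x\text{ monic}}\chi(x)|x|^{-s}$. Given complex numbers $a_m$, indexed by the monic $m$ of degree at most $N_0$, set

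$$I_T(a)=\int_{\mathcal F_T}|L(\tfrac12,\chi)|^2\Big|\sum_m\frac{a_m\chi(m)}{|m|^{1/2}}\Big|^2d\chi,\qquad J_T(a)=\sum_{m,n}\frac{a_m\overline{a_n}}{|[m,n]|}\Big(T-1-\deg\frac{mn}{(m,n)^2}\Big).$$

The "$\theta=1$ conjecture" of [BCH], made there for the Riemann zeta function, translates as follows.

**1.1.2. Conjecture** (Balasubramanian–Conrey–Heath-Brown). *Fix $\theta<1$. If $N_0\le\theta T$ and $a_m\ll_\varepsilon|m|^\varepsilon$, then $I_T(a)=J_T(a)+o(1)$ as $T\to\infty$.*

**1.1.3.** We prove this for every $q$ that is large in terms of $\theta$. The underlying estimate makes no assumption on the coefficients or on the characteristic.

**1.1.4. Theorem.** *There is an absolute constant $C$ such that, whenever $N_0\le T-2$,*
$$|I_T(a)-J_T(a)|\le C^T\,q^{2+(N_0-T)/2}\sum_m\frac{|a_m|^2}{|m|}.$$

**1.1.5. Corollary.** *Conjecture 1.1.2 holds, with a power saving in the conductor $q^T$, for every fixed $q>C^{2/(1-\theta)}$.*

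**1.1.6.** Our second result concerns the exponential sums through which the problem is approached over $\mathbf Z$. Let $\operatorname{res}(f)$ be the coefficient of $t^{-1}$ in $f\in\mathbf F_q((1/t))$. Fix a nontrivial additive character $\psi$ of $\mathbf F_q$, and put $e(f)=\psi(\operatorname{res}f)$. We write $\bar m$ for the inverse of $m$ modulo the denominator.

**1.1.7. Theorem.** *There is an absolute constant $C$ with the following property. Let $0\ne a\in\mathbf F_q[t]$, and let $\alpha,\beta$ be complex functions on the monic polynomials of degrees $M,N$ respectively. Then*
$$\Big|\sum_{(m,n)=1}\alpha_m\beta_n\,e\Big(\frac{a\bar m}{n}\Big)\Big|\le C^{M+N+\deg a}\,q^{\max(M,N)/2}\,\|\alpha\|\,\|\beta\|.$$

**1.1.8. Remark.** The first factor is $|amn|^\varepsilon$ with $\varepsilon=\log_qC$. The exponent $1/2$ is optimal, as a single row or column shows. Because of the exponential factors, neither theorem is useful for small $q$, and a given $q$ covers only $\theta<1-2\log_qC$.

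### 1.2. Long Dirichlet polynomials and Kloosterman fractions

**1.2.1.** For the zeta function, the asymptotic formula was proved in [BCH] for $\theta<1/2$, where only diagonal terms contribute, and for $\theta<4/7$ under Hooley's Hypothesis $R^*$. The full conjecture implies the Lindelöf hypothesis. In the other direction, Lindelöf yields only an upper bound [BCR, §1], and the same is true of Weil's theorem in our setting. Bettin, Chandee and Radziwiłł [BCR] reached $\theta<17/33$ unconditionally. Dong, Robles and Zeindler [DRZ] raised the exponent to $0.518$, and Pascadi [Pa] to $0.532$.

**1.2.2.** These results rest on bounds for Kloosterman fractions. When both variables have size $x$ and the numerator is small, Duke, Friedlander and Iwaniec [DFI] saved $x^{1/48}$ over the trivial bound. This became $x^{1/20}$ in [BC] and $x^{1/12}$ in [Pa]. The expected saving is $x^{1/2}$, which is what Theorem 1.1.7 gives. It is the bilinear case of [BCR, Conjecture 1]. The full trilinear conjecture would imply the $\theta=1$ conjecture. We neither prove nor use it.

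**1.2.3.** Over $\mathbf F_q[t]$, second moments with individual twists are treated in [AM] and the works cited there. Sawin and Shusterman [SS] proved Hypothesis $R^*$ for squarefree moduli and large fixed $q$. The classical arguments turn that hypothesis into $\theta<4/7$ and a saving of $x^{1/4}$, so a different mechanism is needed for the theorems above.

### 1.3. Outline of the proofs

**1.3.1.** Both theorems are bounds for the norm of an explicit matrix. The matrix also makes sense over every $\mathbf F_{q^\nu}$. In Section 2 we show that it suffices to bound its action on trace functions as $\nu\to\infty$, with constants depending arbitrarily on the degrees and on the function.

**1.3.2.** We then place the matrix in a family on which the desired bound holds in mean square, and return to the original member using vanishing cycles. Nothing is known about the sheaf which supplies the coefficients, so the family must be locally trivial by changes of variables that leave its argument fixed. For Kloosterman fractions, varying the numerator gives such a family (Section 3).

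**1.3.3.** The second moment leads to a congruence $xm\equiv yn\pmod Q$. We use two deformations, neither of which is locally trivial everywhere. Varying $Q$ fails on a boundary locus. Inserting a unit $r$ in the congruence fails on the diagonal $xm=yn$. These loci are disjoint, and Proposition 2.2.6 turns this into the required estimate (Section 4). The main term is computed in Section 5.

**1.3.4.** Several ingredients come from earlier work. Reading weights from mean squares is the method of Katz [Ka2] and Xu [Xu]. Kowalski, Michel and Sawin [KMS] combined it with vanishing cycles to pass from averages to individual sums. Deforming a short sum and checking local triviality on a compactification is the approach of [SS]. The use of Katz's Betti number bounds to reach fixed large $q$ follows [Sa].

### 1.4. Conventions

Norms are $\ell^2$ norms for counting measure, or the associated operator norms. The letter $C$ denotes absolute constants, not always the same. In the elementary estimates, implied constants depend only on the degrees involved, so these estimates may be applied over every $\mathbf F_{q^\nu}$. Divisors of polynomials are monic.

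## 2. Trace function formalism

### 2.1. Weights and mean squares

**2.1.1.** A variety is a separated scheme of finite type over $\mathbf F_q$. Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbf Q}_\ell\cong\mathbf C$. A complex is a bounded constructible mixed $\overline{\mathbf Q}_\ell$-complex. We use the theory of weights of [De] and [BBD, §5].

A *trace function* on $\mathcal X$ is a class $f$ in the Grothendieck group of complexes. It defines functions $f_\nu$ on the sets $\mathcal X(\mathbf F_{q^\nu})$. There is a unique expansion $f=\sum c_P[P]$ in simple perverse sheaves, each of which is pure [BBD, 5.3.4]. Let $\operatorname{wt}f$ be the largest weight of a $P$ with $c_P\neq0$, and put $\operatorname{wt}0=-\infty$.

**2.1.2. Lemma.** *We have $\operatorname{wt}f=\limsup_{\nu\to\infty}\log\|f_\nu\|^2/\log q^\nu$.*

*Proof.* If $P$ is perverse of weight $w$, then $\mathcal H^{-i}P$ has weights $\le w-i$ and support of dimension $\le i$. Hence $\|[P]_\nu\|^2\ll_Pq^{\nu w}$. This proves one inequality. For the other, it allows us to assume that every $P$ occurring in $f$ has weight $w=\operatorname{wt}f$.

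Let $\mathcal U$, of dimension $d$, be a sufficiently small smooth open subset of one component of the union of the supports. On $\mathcal U$, each $P$ is either zero or $L_P[d]$. The lisse sheaves $L_P$ are irreducible, pairwise non-isomorphic, and pure of weight $w-d$. By the trace formula and Deligne's bounds,
$$q^{-\nu w}\|f_\nu|_{\mathcal U}\|^2=\sum_{P,P'}c_Pc_{P'}\operatorname{Tr}\big(\mathrm{Frob}^\nu,H^{2d}_c(\mathcal U_{\overline{\mathbf F}_q},L_P\otimes L_{P'}^\vee)(d)\big)+O_f(q^{-\nu/2}).$$
The eigenvalues here have modulus one. By Poincaré duality, the eigenvalue $1$ occurs exactly when $\operatorname{Hom}(L_P,L_{P'})\ne0$, that is, when $P=P'$. The Cesàro mean over $\nu$ is therefore positive. ∎

### 2.2. Specialization

**2.2.1.** Let $s:\mathcal X\to\mathbb A^1$ have zero locus $\mathcal X_0$. Write $\Phi$ for the vanishing cycles of $s$, shifted by $[-1]$. We choose a splitting of the map from the Galois group of $\mathbf F_q((s))$ to that of $\mathbf F_q$, so that $\Phi K$ lives on $\mathcal X_0$.

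The functor $\Phi$ commutes with proper pushforward, smooth pullback, and tensoring with lisse sheaves. It is the identity on complexes supported on $\mathcal X_0$. By Gabber's theorem, $\Phi$ and the shifted nearby cycles are exact for the perverse $t$-structure [Il, 4.5, 4.6]. Thus if $\Phi K=0$, then $\Phi$ kills all simple perverse constituents of $K$. On complexes killed by $\Phi$, the functor $K\mapsto K|_{\mathcal X_0}[-1]$ agrees with shifted nearby cycles, and so commutes with perverse cohomology.

**2.2.2. Definition.** Let $r:\mathcal X\to\mathcal S$ be a morphism. A complex $K$ is *cylindrical over $\mathcal S$* at a geometric point $z$ if, after a finite extension of the ground field, there are a smooth neighborhood $\Omega\to\mathcal X$ of $z$ and a map $\rho:\Omega\to\mathcal W$ such that $(\rho,r):\Omega\to\mathcal W\times\mathcal S$ is smooth and $K|_\Omega$ is pulled back from $\mathcal W$.

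This is an open condition. It implies universal local acyclicity over $\mathcal S$ near $z$, because every complex is universally locally acyclic over a field [SGA, Th. finitude, 2.16]. In particular, $\Phi K=0$ wherever $K$ is cylindrical over the $s$-line.

**2.2.3. Lemma.** *If $\Phi K=0$, then $\operatorname{wt}[K|_{\mathcal X_0}]\le\operatorname{wt}[K]-1$.*

*Proof.* If $P$ has weight $w$ and occurs in $[K]$, then $\Phi P=0$. So $P|_{\mathcal X_0}[-1]$ is perverse, of weights $\le w-1$. ∎

**2.2.4.** When vanishing cycles are present, we record the weight from which they come. For $f=\sum c_P[P]$ and $v\in\mathbf Z$, put
$$\Phi_vf=\sum_{P\text{ of weight }v}c_P[\Phi P].$$
This is additive in $f$. It is zero if $v>\operatorname{wt}f$, and also if $f=[K]$ with $\Phi K=0$.

**2.2.5. Lemma.** *If $\operatorname{wt}(f|_{s\ne0})\le w$ and $\Phi_vf=0$ for all $v>w$, then $\operatorname{wt}f\le w$.*

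*Proof.* The constituents of $f$ of a given weight $v>w$ are supported on $\mathcal X_0$. Their sum, with multiplicities, is therefore $\Phi_vf$. ∎

**2.2.6. Proposition.** *Let $\pi:\mathcal Z\to\mathcal B$ be proper, and let $(s,r):\mathcal B\to\mathbb A^1\times\mathbb A^T$ be a morphism. Fix $r_0\in\mathbb A^T(\mathbf F_q)$, and write $i^*$ for restriction to $r=r_0$. Let $G$ be a complex on $\mathcal Z$. Suppose that at each geometric point with $s=0$ and $r=r_0$, at least one of the following holds:*

*(a) both $\Phi G$ and $\Phi i^*G$ vanish near the point;*

*(b) $G$ is cylindrical over $\mathbb A^T$, with a map $\rho$ through which $s$ factors.*

*Then $\Phi_{v-T}[i^*\pi_*G]=i^*\Phi_v[\pi_*G]$ for every $v$.*

*Proof.* Let $G_{j,w}$ be the graded piece of weight $w$ of ${}^pH^jG$. Define $G'_{j,w}$ likewise for $G'=i^*G[-T]$. Since $\pi$ is proper, ${}^pH^k\pi_*G_{j,w}$ is pure of weight $w+k$. Hence
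$$\Phi_v[\pi_*G]=\sum_{j,w}(-1)^{j+v-w}\big[{}^pH^{v-w}\pi_*\Phi G_{j,w}\big],\tag{1}$$
and similarly for $G'$.

Consider the open set where (b) holds. There $G$ and $i^*G$ are locally smooth pullbacks of one complex on $\mathcal W$, along maps whose relative dimensions differ by $T$. So $i^*[-T]$ carries the perverse and weight filtrations of $G$ to those of $G'$, lowering weights by $T$. The base change map $i^*\Phi\to\Phi i^*$ is an isomorphism on the graded pieces, for the same reason. On this open set we obtain
$$\Phi G'_{j,w-T}\cong i^*\Phi G_{j,w}[-T].\tag{2}$$
Both sides vanish at all other points, by (a). So (2) holds globally.

The complex $\Phi G_{j,w}$ is zero near points of type (a), and cylindrical over $\mathbb A^T$ near points of type (b). By properness, $\pi_*\Phi G_{j,w}$ is universally locally acyclic over $\mathbb A^T$ in a neighborhood of $r=r_0$. Apply §2.2.1 to the coordinates of $r-r_0$, one at a time. It follows that $i^*[-T]$ commutes with the perverse cohomology of this complex. Now compare (1) for $G$ and for $G'$, using (2). ∎

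### 2.3. From trace functions to arbitrary coefficients

**2.3.1. Definition.** Let $\mathcal X,\mathcal Y$ be subvarieties of affine spaces. A *kernel of complexity $\le L$* is a family of matrices $\mathsf A_\nu$, indexed by $\mathcal Y(\mathbf F_{q^\nu})\times\mathcal X(\mathbf F_{q^\nu})$, which is a sum of at most four families of the form
$$(y,x)\longmapsto\pm q^{\nu c}\sum_{z\in\mathcal Z(\mathbf F_{q^\nu}),\ z\mapsto(y,x)}\psi\big(\operatorname{Tr}_{\mathbf F_{q^\nu}/\mathbf F_q}\lambda(z)\big).$$
Here $c\in\mathbf Z$, and $\mathcal Z\subset\mathbb A^d$ is cut out by $d'$ equations of degree $\le2$, with $d+d'\le L$. The map $\mathcal Z\to\mathcal Y\times\mathcal X$ is a coordinate projection, and $\lambda$ has degree $\le1$. Such a kernel and its adjoint send trace functions to trace functions.

**2.3.2.** For $\mathcal Z$ and $\lambda$ as above, the compactly supported cohomology of $\mathcal L_\psi(\lambda)$ on $\mathcal Z_{\overline{\mathbf F}_q}$ has total dimension at most $C^{d+d'}$. This is a special case of [Ka1, Theorem 12].

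**2.3.3. Proposition.** *Let $\mathsf A$ have complexity $\le L$. Suppose that $\operatorname{wt}\mathsf A\alpha\le\operatorname{wt}\alpha+\kappa$ for every trace function $\alpha$ on $\mathcal X$. Then $\|\mathsf A_1\|\le C^{L+1}q^{\kappa/2}$.*

*Proof.* For a trace function $\beta$ on $\mathcal Y$, we have $\|\mathsf A^*\beta\|^2\le\|\beta\|\,\|\mathsf A\mathsf A^*\beta\|$ over every extension. By Lemma 2.1.2,
$$2\operatorname{wt}\mathsf A^*\beta\le\operatorname{wt}\beta+\operatorname{wt}\mathsf A^*\beta+\kappa .$$
So $\mathsf A^*$ also raises weights by at most $\kappa$.

Put $\mathsf G=\mathsf A^*\mathsf A$, and fix $j\geq1$ and $x\in\mathcal X(\mathbf F_q)$. The delta function at $x$ has weight $0$, so $\mathsf G_\nu^j(x,x)\le q^{\nu(j\kappa+o(1))}$. Expand this matrix entry as a sum over closed paths. The trace formula and §2.3.2 express it as a sum of at most $C^{j(L+1)}$ terms $\pm\gamma^\nu$, with $\gamma$ independent of $\nu$. After cancelling opposite terms, the growth bound forces $|\gamma|\le q^{j\kappa}$ for those that remain. Taking $\nu=1$ gives
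$$\|\mathsf A_1\|^{2j}\le\operatorname{Tr}\mathsf G_1^j\le\#\mathcal X(\mathbf F_q)\,C^{j(L+1)}q^{j\kappa}.$$
Take $2j$-th roots and let $j\to\infty$. ∎

## 3. Kloosterman fractions

### 3.1. A large sieve with short numerators

**3.1.1.** We deduce Theorem 1.1.7 from a more general inequality. Fix $a\ne0$, $M\ge0$ and $N\ge1$. In this section $m,n$ are monic of degrees $M,N$. For $0\le H\le N$, let $\mathcal U_H$ be the variety of pairs $(h,n)$ with $\deg(h-1)<H$ and $(ah,n)=1$. Thus $h=1$ on $\mathcal U_0$. Define an operator into functions on $\mathcal U_H$ by
$$(\mathsf A_H\alpha)(h,n)=\sum_{(m,n)=1}\alpha_m\,e(ah\bar m/n).$$

This kernel has complexity $O(M+N+\deg a)$. Indeed, consider the equations
$$mx+nv=ah,\qquad ahx'+nv'=1,$$
with $\deg x,\deg x'<N$ and $\deg v,\deg v'<M+N+\deg a$. They have one solution if $(ahm,n)=1$, and none otherwise. The phase is the coefficient of $t^{N-1}$ in $x$.

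**3.1.2. Theorem.** *We have $\|\mathsf A_H\|\le C^{M+N+\deg a}q^{\max(M,H+N)/2}$.*

The case $H=N$ is essentially the classical large sieve.

**3.1.3. Lemma.** *We have $\|\mathsf A_N\|^2\le2^{M+N}q^{\max(M,2N)}$.*

*Proof.* The number $|\sum\alpha_me(m\vartheta)|$ depends only on the coefficients of $t^{-1},\dots,t^{-M}$ in $\vartheta$. Distinct reduced fractions modulo $\mathbf F_q[t]$ with denominators of degree $N$ differ within the first $2N$ such coefficients. So Parseval's identity gives, for all $M,N\ge0$,
$$\sum_n\sum_{r\bmod n}^*\Big|\sum_m\alpha_me(rm/n)\Big|^2\le q^{\max(M,2N)}\|\alpha\|^2,\tag{3}$$
where the star restricts to units.

Expand the square in $\|\mathsf A_N\alpha\|^2$, and substitute $ah\equiv-rmm'$ in the term indexed by $m,m'$. The result is the left side of (3) with the extra condition $(m,n)=1$. Detect this condition by $\sum_{d\mid(m,n)}\mu(d)$, and apply Cauchy–Schwarz over the at most $2^N$ divisors of $n$. A unit modulo $n/d$ has at most $|d|$ lifts modulo $n$, so (3) yields
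$$\|\mathsf A_N\alpha\|^2\le2^N\sum_d|d|\max\Big(\frac{q^M}{|d|},\frac{q^{2N}}{|d|^2}\Big)\sum_{d\mid m}|\alpha_m|^2.$$
Finally, $m$ has at most $2^M$ divisors. ∎

### 3.2. Shortening the numerator

**3.2.1. Proposition.** *If $H<N$ and $M\le H+N$, then $\operatorname{wt}\mathsf A_H\alpha\le\operatorname{wt}\mathsf A_{H+1}\alpha-1$ for every trace function $\alpha$.*

*Proof.* Let $s$ be the coefficient of $t^H$ in $h-1$, so that $\mathcal U_H\subset\mathcal U_{H+1}$ is the locus $s=0$. Write $\alpha=[K]$. Embed the monic polynomials in the space $\mathbb P^M$ of nonzero polynomials of degree $\le M$ modulo scalars. Let $G$ be the extension by zero of $K\otimes\mathcal L_\psi(\operatorname{res}(ah\bar m/n))$ to $\mathbb P^M\times\mathcal U_{H+1}$. Its proper pushforward to $\mathcal U_{H+1}$ has class $\mathsf A_{H+1}\alpha$. By Lemma 2.2.3, it suffices to show that $\Phi G=0$.

Fix a geometric point $([f^\circ],h^\circ,n^\circ)$ with $s=0$. Factor $f^\circ=g_0^\circ g_1^\circ$, where $g_1^\circ$ is prime to $n^\circ$, and $g_0^\circ$ is monic of degree $d\le M$ with all its roots among those of $n^\circ$. Multiplication $\mathbb A^d\times\mathbb P^{M-d}\to\mathbb P^M$ is étale at this coprime pair. Normalizing one coefficient of the second factor, we obtain an étale chart $\Sigma$ with coordinates $(g_0,g_1)$. Let $\lambda$ be the coefficient of $t^{M-d}$ in $g_1$. The monic locus is $\lambda\ne0$, and there $m=g_0g_1/\lambda$.

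Choose an affine neighborhood $\Omega\subset\Sigma\times\mathcal U_{H+1}$ of the point on which $g_1$ has an inverse $v$ modulo $g_0n$, and on which $ah$ is invertible modulo $g_0$. Put
$$y=g_1n\,(ah)^{-1}\bmod g_0,\qquad\rho=(g_0,g_1,y):\Omega\to\Sigma\times\mathbb A^d .$$
The condition $(m,n)=1$ says that $y$ is a unit modulo $g_0$. Where it holds, write $g_0\bar g_0+n\bar n=1$. Then
$$\operatorname{res}\frac{ah\bar m}{n}=\lambda\operatorname{res}\frac{ahv\bar g_0}{n}=\lambda\operatorname{res}\frac{ahv}{g_0n}-\lambda\operatorname{res}\frac{\bar y}{g_0}.$$
The first term on the right is regular on all of $\Omega$, since $g_0n$ is monic. The second factors through $\rho$. So $G|_\Omega$ is a lisse sheaf tensored with a pullback along $\rho$.

It remains to check that $(\rho,s)$ is smooth at the point. Hold $g_0,g_1,s$ fixed. The remaining tangent vectors are the pairs $(\delta h,\delta n)$ with $\deg\delta h<H$ and $\deg\delta n<N$. On them, $dy$ is a unit times $h^\circ\delta n-n^\circ\delta h$ modulo $g_0^\circ$. The map
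$$(\delta h,\delta n)\longmapsto h^\circ\delta n-n^\circ\delta h$$
is injective because $(h^\circ,n^\circ)=1$. It is therefore a bijection onto the polynomials of degree $<H+N$. These represent every class modulo $g_0^\circ$, since $d\le H+N$. ∎

*Proof of Theorem 3.1.2.* The norm of $\mathsf A_H$ increases with $H$. If $M\ge2N$, the claim follows from Lemma 3.1.3. Otherwise we may increase $H$ until $M\le H+N$, without changing the claimed bound. Lemmas 3.1.3 and 2.1.2 give $\operatorname{wt}\mathsf A_N\alpha\le\operatorname{wt}\alpha+2N$. Applying Proposition 3.2.1 a total of $N-H$ times gives $\operatorname{wt}\mathsf A_H\alpha\le\operatorname{wt}\alpha+H+N$. Now use Proposition 2.3.3. ∎

*Proof of Theorem 1.1.7.* Split the sum according to $d=(a,n)$, which takes at most $2^{\deg a}$ values. Cancel $d$ from the fraction, and absorb the condition $(m,d)=1$ into $\alpha$. If $n=d$, apply Cauchy–Schwarz. Otherwise apply Theorem 3.1.2 with $H=0$, numerator $a/d$, and moduli $n/d$. ∎

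## 4. A congruence with two arbitrary coefficients

### 4.1. The counting theorem

**4.1.1.** Let $V_d$ be the space of polynomials in $u$ of degree $\le d$, with $V_d=0$ for $d<0$. Let $V_d^1$ consist of those with constant term $1$. We regard elements of $V_d$ as binary forms of degree $d$, and take greatest common divisors and least common multiples in that sense. We will use the standard fact that, in degrees $\ge\deg[f,g]$, the ideal generated by two nonzero forms $f,g$ consists of all multiples of their greatest common divisor.

For integers $b,c$ put
$$\mathcal E(b,c)=\max(1,q^b)+\max(q^b,q^c)-q^b .$$
Note that $|\mathcal E(b,c)-1-q^c|\le q^b$.

**4.1.2.** Let $T\ge1$, $0\le M\le N\le T$ and $D<M+T$. Put $X=D-M$ and $Y=D-N$, so that $Y\le X<T$. For $m\in V_M^1$ and $n\in V_N^1$, set
$$R_T^D(m,n)=\#\{(x,y)\in V_X\times V_Y:\ xm\equiv yn\bmod u^T\},$$
$$b=D+1-\deg[m,n],\qquad c=X+Y+2-T,\qquad\kappa=X+Y+N-T .$$

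**4.1.3. Theorem.** *The matrix $\mathsf A(n,m)=R_T^D(m,n)-\mathcal E(b,c)$ has norm at most $C^Tq^{3+\kappa/2}$.*

**4.1.4.** Let $S_d$ be the number of solutions of $xm=yn$ in $V_{d-M}\times V_{d-N}$. Then $S_d=\max(1,q^{d+1-\deg[m,n]})$. If $D<T$, then $c\le b$ and $R_T^D=S_D=\mathcal E(b,c)$. So we assume that $H:=D-T\ge0$. Observe that $H\le X$ and $\kappa=X+H=2X+M-T$.

We have
$$\mathcal E(b,c)=S_D+q^cS_{D-c}-q^{D-M-N}S_{M+N},$$
so $\mathsf A$ is a kernel of complexity $O(T)$. Fix a trace function $\alpha=[K]$ on $V_M^1$. By Proposition 2.3.3, it is enough to prove
$$\operatorname{wt}\mathsf A\alpha\le\operatorname{wt}\alpha+\kappa+6.\tag{4}$$

### 4.2. Two mean values

**4.2.1. Lemma.** *Let $F$ be monic with $\deg F\ge M$, and let $0\le Z\le X$. Put*
$$R_F(\xi)=\#\{(x,z)\in V_X\times V_Z:\ x\xi\equiv z\bmod F\},$$
$$\mathcal E_F(m)=\mathcal E\big(X+1-\deg F+\deg(m,F),\ X+Z+2-\deg F\big).$$
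*For every function $\alpha$ on $V_M\setminus0$,*
$$\frac1{\varphi(F)}\sum_{r\bmod F}^*\Big|\sum_m\alpha_m\big(R_F(rm)-\mathcal E_F(m)\big)\Big|^2\ll\frac{q^{X+Z+5}}{|F|}\|\alpha\|^2 .$$

*Proof.* We first bound the variance in $r$ of $\sum\alpha_mR_F(rm)$. Sort the terms by $d=(x,F)$ and $d'=(m,F/d)$, for which there are $O(1)$ possibilities. Write $F=dd'F'$, $x=dx'$ and $m=d'm'$. A solution has $z=dd'z'$, with $z'$ congruent to the unit $x'm'r$ modulo $F'$. These terms therefore contribute
$$\frac1{\varphi(F')}\sum_{\chi\bmod F'}\chi(r)\sum_{m'}\alpha_{d'm'}\chi(m')\sum_{\substack{x'\in V_{X-\deg d}\\(x',F/d)=1}}\chi(x')\sum_{z'\in V_{Z-\deg dd'}}\bar\chi(z').$$

The principal characters give the mean over $r$. For the others, Weil's Riemann hypothesis bounds the last two sums by $O(q^{1+X/2}|d|^{-1/2})$ and $O(q^{1+Z/2}|dd'|^{-1/2})$. Each class modulo $F'$ contains at most $q|d|$ of the $m'$. By orthogonality, the variance is
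$$\ll\sum_{d,d'}\frac{q|d|}{|F'|}\cdot\frac{q^{X+Z+4}}{|d|^2|d'|}\|\alpha\|^2\ll\frac{q^{X+Z+5}}{|F|}\|\alpha\|^2 .$$

Next we compute the mean of $R_F(rm)$. Now put $g=(m,F)$ and $F'=F/g$. There are $\max(1,q^{X+1}/|F'|)$ solutions with $z=0$. Any other solution has $z=gz'$ with $z'\neq0$. Fix $z'$ and let $d=(z',F')$. As $r$ varies, the class of $x$ modulo $F'$ runs uniformly over the classes whose greatest common divisor with $F'$ is $d$. By Möbius inversion, the mean number of $x$ is
$$\frac{\#\{x'\in V_{X-\deg d}:(x',F'/d)=1\}}{\varphi(F'/d)}=\frac{q^{X+1}}{|F'|}+O\Big(\frac{|d|}{|F'|}\Big).$$
There are $\max(1,q^{Z+1}/|g|)-1$ choices of $z'$, and $\sum_{z'\ne0}|(z',F')|\ll q^{Z+1}/|g|$. So the mean of $R_F(rm)$ is $\mathcal E_F(m)+O(q^{Z+1}/|F|)$. By Cauchy–Schwarz, this error contributes $O(q^{M+2Z+3}|F|^{-2}\|\alpha\|^2)$. That is acceptable, since $Z\le X$ and $q^M\le|F|$. ∎

**4.2.2. Construction.** Let $\mathcal B$ be the variety of tuples
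$$(s,Q_1,r,n)\in\mathbb A^1\times V_{T-1}\times V_{T-1}\times V_N^1$$
such that $rn$ is prime to $Q:=u^T+sQ_1$. Let $\mathcal B_1$ be the locus $r=1$. Define trace functions on $\mathcal B$ by
$$f=\sum_m\alpha_m\,\#\{(x,y)\in V_X\times V_Y:\ xm\equiv ryn\bmod Q\},$$
$$\sigma=\sum_m\alpha_m,\qquad\eta=\sum_m\alpha_m\,\mathcal E(b,c).$$
Thus $\sigma$ is constant, and $\eta$ depends only on $n$. Let $f^*$ be the part of $f$ coming from $y\ne0$. Put
$$\Delta=(f^*+\sigma-\eta)|_{\mathcal B_1},\qquad w_0=\operatorname{wt}\alpha+\kappa+T+6 .$$

**4.2.3. Proposition.**

*(i) There is a constant trace function $\sigma'$ with $\operatorname{wt}(f^*-\sigma')\le w_0+T$.*

*(ii) We have $\operatorname{wt}(\Delta|_{s\ne0})\le w_0$.*

*(iii) On the locus $s=0$, which is $V_{T-1}\times V_N^1$, we have $\Delta(Q_1,n)=(\mathsf A\alpha)(n)$.*

*Proof.* Use the notation of Lemma 4.2.1 with $F=Q$ and $Z=Y$. There are $\max(1,q^{X+1-T}|(m,Q)|)$ solutions with $y=0$, and $X+1\le T$. Hence the two functions
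$$f-f^*-\sigma,\qquad\sum_m\alpha_m\mathcal E_Q(m)-\sigma\,\mathcal E(X+1-T,c)\tag{5}$$
vanish at $s=0$, where $(m,Q)=1$. This proves (iii).

Elsewhere both functions are $O(\gamma(Q))$, where $\gamma(Q)=q^{X+1-T}\sum_m|\alpha_m|\,|(m,Q)|$. Use $|(m,Q)|\le\sum_{d\mid(m,Q)}|d|$, and apply Cauchy–Schwarz first in $d$ and then in $m$. Summing over monic $Q$ of degree $T$, we get
$$\sum_Q\gamma(Q)^2\ll q^{2X+2-2T}\sum_d\frac{q^T}{|d|}\,|d|^2\,\frac{q^{M+1}}{|d|}\sum_{d\mid m}|\alpha_m|^2\ll q^{\kappa+3}\|\alpha\|^2 .$$
Each $Q$ arises from $q-1$ pairs $(s,Q_1)$ with $s\ne0$, and $N\le T$. So the functions (5) have squared norm $O(q^{\kappa+T+4}\|\alpha\|^2)$ on $\mathcal B_1$, and $O(q^{\kappa+2T+4}\|\alpha\|^2)$ on $\mathcal B$.

For (i), note that $f=\sum\alpha_mR_Q(m\,\overline{rn})$. Apply Lemma 4.2.1 for each $(s,Q_1,n)$ to obtain
$$\Big\|f-\sum_m\alpha_m\mathcal E_Q(m)\Big\|^2\ll q^{T+1}q^Nq^T\cdot q^{X+Y+5-T}\|\alpha\|^2=q^{\kappa+2T+6}\|\alpha\|^2 .$$
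Combine this with the bounds for (5), and use Lemma 2.1.2.

For (ii), we exchange the roles of $Q$ and $n$. At $r=1$ we are counting solutions of $xm=yn+hQ$ with $h\in V_H$. Equivalently, we count pairs $(x,h)$ such that the form $n$ divides $xm-hQ$. Only large ground fields matter. So, for each $n$, we may make a linear change of variables in the forms after which $n$ is a multiple of a monic polynomial of degree $N$.

The count is then $R_n(m\bar Q)$, now with $Z=H$, and $\mathcal E_n(m)=\mathcal E(b,c)$. It is unchanged by scaling $Q$. We may therefore bound a sum of squares over our $Q$ by $(q-1)^{-1}$ times the sum over all forms of degree $T$ prime to $n$. These cover the units modulo $n$ evenly, since $T\ge N$. By Lemma 4.2.1, the squared norm of $f-\eta$ on $\{r=1,\ s\ne0\}$ is
$$\ll q^{T+1}q^N\cdot q^{X+H+5-N}\|\alpha\|^2=q^{\kappa+T+6}\|\alpha\|^2 .$$
Again combine this with (5) and Lemma 2.1.2. ∎

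### 4.3. Local structure of the family

**4.3.1. Construction.** If $0\ne y\in V_Y$, then $ryn\not\equiv0\bmod Q$, because $Y<T$. Let
$$\mathcal Z\subset\mathbb P(V_M)\times\mathbb P(V_X)\times\mathbb P(V_Y)\times\mathcal B$$
be the closed subvariety on which $xm\equiv\epsilon\,ryn\bmod Q$ for some scalar $\epsilon$. The projection $\pi:\mathcal Z\to\mathcal B$ is proper, and the locus $\epsilon\ne0$ is open.

Extend $K$ by zero from $V_M^1$ to $\mathbb P(V_M)$, and tensor it with $R\Gamma_c(\mathbb G_m)$ to account for scaling $(x,y)$. Pull the result back to $\{\epsilon\ne0\}$, and extend by zero to a complex $G$ on $\mathcal Z$. Then $[\pi_*G]=f^*$.

**4.3.2. Proposition.** *The hypothesis of Proposition 2.2.6 holds for $G$, with $r_0=1$. Condition (b) holds where $\epsilon=0$, and condition (a) holds where $\epsilon\ne0$.*

*Proof.* Both conditions are smooth-local, so we treat $m,x,y$ as nonzero vectors. Mark the coordinates of the given point by $\circ$. We have $Q^\circ=u^T$ and $r^\circ=1$. The tangent space of $V_N^1$ is complementary to the line through $n^\circ$. Hence the differential of $(y,n)\mapsto yn$ has image $n^\circ V_Y+y^\circ V_N$.

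*The boundary $\epsilon^\circ=0$.* We claim that
$$m^\circ V_X+n^\circ V_Y+y^\circ V_N+u^TV_H=V_D.\tag{6}$$
The left side is the degree $D$ part of the ideal generated by $m^\circ,n^\circ,y^\circ,u^T$. We apply §4.1.1 three times. First, $y^\circ$ and $n^\circ$ generate all multiples of $g=(y^\circ,n^\circ)$ in degree $D=Y+N$. Next, $\deg g+M\le Y+M\le D$, so we obtain all multiples of $g'=(g,m^\circ)$. Finally, $x^\circ m^\circ=u^Th$ with $0\ne h\in V_H$. The form $g'$ divides $m^\circ$, and it is prime to $u$ because it divides $n^\circ$. So $g'$ divides $h$, and $\deg g'+T\le D$. This proves (6).

Identify residues modulo $Q$ with $V_{T-1}$. Let $V''\subset V_X$ be the kernel of multiplication by $m^\circ$ modulo $u^T$. Choose a complement $V'$ to this kernel, and a complement $J\subset V_{T-1}$ to the image. For $(m,Q)$ near $(m^\circ,Q^\circ)$ we have $V_{T-1}=mV'\oplus J$. Let $p$ be the resulting projection onto $J$, which depends on $(m,Q)$.

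Write $x=x'+x''$. The congruence determines $x'$ from the other variables, and otherwise says that $p(x''m)=\epsilon\,p(ryn)$. So our variety is locally the inverse image of
$$\mathcal W=\{(m,s,Q_1,x'',\epsilon,j):\ j\in J,\ p(x''m)=\epsilon j\}$$
under the map which replaces $(y,n,r)$ by $j=p(ryn)$. By (6), the differential of $j$ in the variables $(y,n)$ is surjective. Hence the map to $\mathcal W\times\mathbb A^T$ is smooth at the point. Both $G$ and $s$ are pulled back from $\mathcal W$, which proves (b).

*The locus $\epsilon^\circ\neq0$, with $r$ varying.* Normalize $\epsilon=1$. In the variables $(y,r)$, the differential of $ryn$ is $n^\circ(\delta y+y^\circ\delta r)$. This is surjective modulo $u^T$, because $y^\circ$ vanishes to order at most $Y$ at $u=0$. So the variety is smooth over the space of pairs $(m,s)$. As $G$ depends only on $m$, it is cylindrical over the $s$-line. Thus $\Phi G=0$ near the point.

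*The locus $\epsilon^\circ\ne0$, with $r=1$.* The equation is now $xm=yn+hQ$, with $h\in V_H$. Change variables linearly so that none of $m^\circ,y^\circ,n^\circ,Q^\circ$ vanishes at infinity. Eliminating $x$ leaves the condition $m\mid yn+hQ$.

Étale-locally, factor $m=m_0m_1$ and $y=y_0y_1$. Here $m_0,y_0$ are monic, the roots of $m_0^\circ,y_0^\circ$ are among those of $n^\circ$, and $m_1^\circ,y_1^\circ$ are prime to $n^\circ$. Near the point, $Q$ is invertible modulo $m_0$, and $y_0$ is invertible modulo $m_1$. Put
$$v_0=y_1n\,Q^{-1}\bmod m_0,\qquad v_1=y_1n+hQ\,y_0^{-1}\bmod m_1 .$$
The condition becomes
$$y_0v_0+h\equiv0\bmod m_0,\qquad v_1=0,$$
in which $Q$ no longer appears.

Since $y_1^\circ$ and $n^\circ$ are coprime, the differential of $(y_1,n)\mapsto y_1n$ reaches every polynomial of degree $\le N$. As $N\ge M$, the differential of $(v_0,v_1)$ in the variables $(y_1,n)$ is surjective. So our variety is smooth over the product of the $s$-line with
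$$\mathcal W=\{(m_0,m_1,y_0,h,v_0):\ y_0v_0+h\equiv0\bmod m_0\}.$$
The complex $i^*G$ depends only on $m$, so it is pulled back from $\mathcal W$. Thus $\Phi i^*G=0$ near the point, which completes (a). ∎

*Proof of Theorem 4.1.3.* The functions $\sigma,\sigma',\eta$ are classes of complexes that are cylindrical over the $s$-line, so every $\Phi_v$ kills them. Proposition 4.2.3(i) gives $\Phi_vf^*=0$ for $v>w_0+T$. Propositions 2.2.6 and 4.3.2 then give $\Phi_v\Delta=0$ for $v>w_0$. By Proposition 4.2.3(ii) and Lemma 2.2.5, we have $\operatorname{wt}\Delta\le w_0$.

Finally, Proposition 4.2.3(iii) shows that $q^{\nu T}\|(\mathsf A\alpha)_\nu\|^2\le\|\Delta_\nu\|^2$. By Lemma 2.1.2, $\operatorname{wt}\mathsf A\alpha\le w_0-T$, which is (4). ∎

## 5. The twisted second moment

### 5.1. Reduction to the congruence

**5.1.1.** We identify a monic polynomial $m(t)$ of degree $M$ with $u^Mm(1/u)\in V_M^1$. This respects products and greatest common divisors. For $\chi\in\mathcal F_T$, the sum of $\chi(x)$ over monic $x$ of a given degree $\ge T-1$ is zero.

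For monic $f,g$, the integral of $\chi(f)\bar\chi(g)$ over $\mathcal F_T$ vanishes unless $\deg f=\deg g$. If the degrees agree, it equals
$$\frac{q\,\mathbf 1[f\equiv g\bmod u^T]-\mathbf 1[f\equiv g\bmod u^{T-1}]}{q-1}.$$

**5.1.2.** Let $m,n$ have degrees $M\le N$; the opposite case is symmetric. The coefficient of $a_m\overline{a_n}$ in $I_T(a)$ is then
$$\sum_{D=N}^{M+T-2}q^{-D}\,\frac{qU_T^D-U_{T-1}^D}{q-1},\tag{7}$$
where $U_T^D$ counts the solutions of $xm\equiv yn\bmod u^T$ in $V_X^1\times V_Y^1$.

Every solution in $V_X\times V_Y$ has $x(0)=y(0)$. Those with $x(0)=0$ are counted by $R_{T-1}^{D-1}$. Hence
$$U_T^D=\frac{R_T^D-R_{T-1}^{D-1}}{q-1},$$
and likewise with $T-1$ in place of $T$. Since $N,X\le T-2$, Theorem 4.1.3 applies to all four counts that now appear in (7).

### 5.2. The main term

*Proof of Theorem 1.1.4.* Replace each of the four counts by its main term. Then $U_T^D$ becomes
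$$\frac{\mathcal E(b,c)-\mathcal E(b-1,c-1)}{q-1}=q^{-1}\big(\max(q^b,q^c)-q^b\,\mathbf 1[b\le0]\big),$$
and $U_{T-1}^D$ becomes the same expression with $c+1$ in place of $c$. So the summand of (7) becomes
$$q^{b-1-D}\big(\mathbf 1[c<b]-\mathbf 1[b\le0]\big)=\frac{\mathbf 1[D\le T+E-2]-\mathbf 1[D<M+N-E]}{|[m,n]|},$$
where $E=\deg(m,n)$. In the range of (7), the first condition holds for $T+E-1-N$ values of $D$, and the second for $M-E$ values. The difference is $T-1-(M+N-2E)$. The main terms therefore add up to $J_T(a)$.

It remains to bound the errors. Each of the four counts enters (7) with a coefficient of absolute value at most $4q^{-D-1}$. For each, the exponent in Theorem 4.1.3 is at most $3+(\kappa+1)/2$. Also $2D=X+Y+M+N$. So the error from a given triple $(M,N,D)$ is at most
$$C^Tq^{2+(N-T)/2}\Big(\sum_{\deg m=M}\frac{|a_m|^2}{|m|}\Big)^{1/2}\Big(\sum_{\deg n=N}\frac{|a_n|^2}{|n|}\Big)^{1/2}.$$
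Here we used that the only count with exponent $3+(\kappa+1)/2$, namely $R^D_{T-1}$, has the smaller coefficient $q^{-D}(q-1)^{-2}$; the other three have exponent at most $3+\kappa/2$. There are at most $T^3$ triples, and $N\le N_0$. Enlarging $C$ completes the proof. ∎
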